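\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title[Faithful actions and finiteness of branching]
{Reebless foliations:\\ faithful actions on leaf spaces\\ and finiteness of branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\Su}{S^1_{\mathrm{univ}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\begin{abstract}
Let $\F$ be a Reebless foliation with branching on a closed $3$-manifold $M$. We show that $\pi_1(M)$ acts faithfully on the leaf space of the universal cover, unless $\F$ is pulled back from a torus or a Klein bottle by a circle fibration. This exception is never taut. If $M$ is hyperbolic, the number of pairwise incomparable leaves fixed by a nontrivial element is uniformly bounded. The bound comes from a structure theorem valid for every $M$: there are only finitely many branching leaves in $M$, and each has a loop with contracting holonomy on the branching side. We also answer two questions of Kano on stabilizers of branch loci.
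\end{abstract}

\maketitle

\section{Introduction}

In this article $M$ is a closed connected oriented $3$-manifold, $G=\pi_1(M)$, and $\F$ is a transversely oriented codimension one $C^0$ foliation of $M$ without Reeb components. Let $L$ be the leaf space of the lifted foliation of the universal cover $\wM$. The deck transformations define the \emph{natural action} of $G$ on $L$. The foliation has \emph{branching} when $L$ is not Hausdorff. It is \emph{taut} when some closed transversal meets all leaves, and \emph{leafwise hyperbolic} when its leaves carry a continuous family of metrics of curvature $-1$. We assume these last two properties only where we say so.

Kano \cite[Theorem 3.2]{kano} proved that the natural action is faithful if $\F$ is taut, is leafwise hyperbolic and has branching. For a general taut foliation, Calegari and Dunfield \cite[Theorem 7.10]{cd} obtain a faithful action after changing the foliation. Our first result removes both of Kano's additional hypotheses and finds all the exceptions.

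\medskip\noindent
{\bf Theorem \ref{faithful}.} {\it
Suppose $\F$ has branching. The natural action has nontrivial kernel if and only if $M$ is a circle bundle over a torus or a Klein bottle and $\F$ is the pullback of a foliation of the base. In particular, it is faithful for every taut foliation with branching.}
\medskip

Faithfulness says that each $\alpha\ne1$ moves some leaf. In hyperbolic manifolds much more is true. Two leaves in $\wM$ are \emph{comparable} if some transversal meets both. As in \cite{kano}, let $C_\alpha$ be the set of $\lambda\in L$ which are comparable with $\alpha\lambda$. It contains every leaf fixed by $\alpha$.

\medskip\noindent
{\bf Theorem \ref{width}.} {\it
If $M$ is hyperbolic, there is a number $w=w(\F)$ such that, for every nontrivial $\alpha\in G$, the set $C_\alpha$ contains at most $w$ pairwise incomparable leaves.}
\medskip

Thus any $w+1$ pairwise incomparable leaves suffice to detect all nontrivial elements. The proof depends on the next theorem, which is the central result of the article. Call $\lambda\in L$ a \emph{branching leaf} if an embedded interval $\{\nu_t\mid0<t\le1\}$ in $L$ converges, as $t\to0$, both to $\lambda$ and to some other leaf. The side of $\lambda$ containing the $\nu_t$ is a \emph{branching side}. We write $\underline\lambda$ for the image of $\lambda$ in $M$.

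\medskip\noindent
{\bf Theorem \ref{finite}.} {\it
There are only finitely many $G$-orbits of branching leaves. For each branching side of a leaf $\lambda$, some loop in $\underline\lambda$ has contracting holonomy on that side.}
\medskip

For the weak foliations of an Anosov flow, the finiteness and periodicity of branching leaves is a theorem of Fenley \cite{fen}, whose proof uses the dynamics of the flow. For Reebless foliations, Fenley and Potrie \cite[Proposition 3.3]{fp} showed that nonseparated leaves at finite Hausdorff distance project to compact leaves. Theorem \ref{finite} requires no Anosov or pseudo-Anosov flow and no bound on distances.

The set $B$ of all limits of an interval $\{\nu_t\}$ as above is a \emph{branch locus}. For leafwise hyperbolic foliations, Kano \cite[Theorems 5.3 and 5.6]{kano} showed that a finite branch locus either has trivial stabilizer and projects to planes, or has stabilizer $\Z$ and projects to cylinders. Whether the first case occurs was left open \cite[Remark 5.4]{kano}. It does not.

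\medskip\noindent
{\bf Theorem \ref{loci}.} {\it
There are finitely many $G$-orbits of branch loci. For each branch locus $B$, the group $\stab(B)$ acts on $B$ with finitely many orbits and infinite point stabilizers. If $\F$ is leafwise hyperbolic, then $B$ is finite if and only if $\stab(B)\cong\Z$, and in that case every leaf of $B$ projects to a cylinder.}
\medskip

Example \ref{divisible} settles the other question left open there \cite[Remark 5.8]{kano}: the stabilizer of a finite branch locus can be generated by a proper power.

Section 2 collects background. In Section 3 we determine the kernel of the natural action. Theorem \ref{finite} is proved for hyperbolic leaves in Section 4, and in general in Section 5. Sections 6 and 7 apply it to comparable sets and to branch loci.

\section{Leaf space and universal circle}

By \cite{smooth} we may assume that the leaves are smooth and vary continuously in the smooth topology. Fix a Riemannian metric and a smooth flow $\psi$ positively transverse to $\F$.

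Suppose $\F$ has branching. By Reeb stability no leaf is a sphere. By Novikov's theorem \cite{nov,sol}, $M$ is aspherical, so $G$ is torsion-free. Moreover, the leaves in $\wM$ are properly embedded planes, and a transversal in $\wM$ meets each of them at most once. Hence $L$ is an oriented simply connected $1$-manifold, and $\stab(\lambda)\cong\pi_1(\underline\lambda)$. We write $\lambda<\mu$ if a positive transversal runs from $\lambda$ to $\mu$. Comparable leaves bound a unique embedded interval $[\lambda,\mu]\subset L$. Distinct nonseparated leaves are incomparable.

An invariant transverse measure $m$ has an Euler characteristic $\chi(m)$, its pairing with the Euler class of the foliation. We use three facts about transversely oriented foliations of closed oriented $3$-manifolds.
\begin{itemize}
\item If no leaf is a sphere, then $\chi(m)\le0$ for all $m$ \cite{con,can}.
\item If $\chi(m)<0$ for all $m\ne0$, the foliation is leafwise hyperbolic. This applies to taut foliations of hyperbolic manifolds \cite{can,book}.
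\item A foliation without torus leaves is taut \cite{good,book}.
\end{itemize}

Now let $\F$ be leafwise hyperbolic, hence taut. The ideal circles $S^1_\infty(\lambda)$ form a bundle $E_\infty\to L$. Along a transversal it is identified with the unit tangent bundle of the leaves by taking endpoints of geodesic rays. The universal circle of Thurston and Calegari--Dunfield \cite[\S6]{cd} is a circle $\Su$ with an orientation preserving $G$-action, together with maps $\phi_\lambda:\Su\to S^1_\infty(\lambda)$ of degree one with connected fibers. A fiber which is not a point is a \emph{closed gap}. Let $\core(\lambda)$ be the complement of the interiors of the closed gaps of $\phi_\lambda$. It is mapped onto $S^1_\infty(\lambda)$. The following hold.
\begin{enumerate}
\item[(U1)] $\phi_{g\lambda}\circ g=g\circ\phi_\lambda$ for $g\in G$.
\item[(U2)] If $\lambda,\mu$ are incomparable, then $\core(\mu)$ lies in one closed gap of $\phi_\lambda$.
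\item[(U3)] The map $\Su\times L\to E_\infty$, $(\sigma,\lambda)\mapsto\phi_\lambda(\sigma)$, is continuous.
\end{enumerate}
Property (U3) is often included in the definition, as in \cite{book}. It follows from the construction in \cite{cd}, where every point of $S^1_\infty(\lambda)$ is the value $\phi_\lambda(\sigma')$ of a special section $\sigma'$, for which $\kappa\mapsto\phi_\kappa(\sigma')$ is continuous at $\lambda$. Indeed, given $(\sigma,\lambda)$, take two special sections through points close to $\phi_\lambda(\sigma)$ on either side, and a third through a distant point. The first two bound a neighborhood of $\sigma$ not containing the third. For $\kappa$ near $\lambda$, monotonicity forces $\phi_\kappa$ to map this neighborhood into the short arc between their values.

For $y$ in a leaf $\nu$, let $\angle_y(\sigma,\sigma')$ be the visual angle at $y$ between $\phi_\nu(\sigma)$ and $\phi_\nu(\sigma')$. By (U1) and (U3), this is a $G$-invariant continuous function on $\wM\times\Su\times\Su$.

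\section{Faithfulness of the action}

Let $H$ be the kernel of the natural action. The following lemma is a topological substitute for \cite[Lemma 3.1]{kano}.

\begin{lem}\label{cyclic}
If $\F$ has branching, then $H$ is trivial or infinite cyclic.
\end{lem}

\begin{proof}
The foliation of $X=\wM/H$ has leaf space $L$ and no holonomy. The inclusion of each leaf in $X$ is an isomorphism on fundamental groups. Let $\nu_t$ converge to distinct leaves $\lambda,\mu$, and let $\alpha,\beta\in H$. Choose a wedge of two loops representing $\alpha,\beta$ in $\lambda/H$, and another in $\mu/H$. For small $t$ they lift along $\psi$ to disjoint wedges in $\nu_t/H$, each carrying a conjugate of $\langle\alpha,\beta\rangle$. So any two elements of $\langle\alpha,\beta\rangle$ are represented by disjoint closed curves in the orientable surface $\nu_t/H$.

A noncyclic subgroup of an orientable surface group contains two elements which cannot be so represented. This is clear for a torus, and otherwise follows because a nonelementary Fuchsian group has two crossing axes. Therefore $\langle\alpha,\beta\rangle$ is cyclic. Thus $H$ is an abelian surface group other than $\Z^2$.
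\end{proof}

\begin{thm}\label{faithful}
Suppose $\F$ has branching. The natural action has nontrivial kernel if and only if $M$ is a circle bundle over a torus or a Klein bottle and $\F$ is the pullback of a foliation of the base. In particular, it is faithful for every taut foliation with branching.
\end{thm}

\begin{proof}
For such a pullback, the class of the fiber is nontrivial and fixes every leaf. Conversely, suppose $H\ne1$. By Lemma \ref{cyclic}, $H=\langle h\rangle$, and the leaves of $X=\wM/H$ are open annuli. We shall rotate them simultaneously.

The leafwise distance from $x\in\wM$ to $hx$ is upper semicontinuous in $x$. It is $G$-invariant, since every conjugate of $h$ is $h^{\pm1}$. So it is bounded by a constant $C$. Each leaf of $X$ contains a minimizing geodesic joining its two ends. Every essential loop meets this geodesic, so the whole leaf lies within distance $C$ of it. Leaves have bounded geometry, and hence linear area growth. They are therefore parabolic, that is, conformally equivalent to $\C/\Z$.

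For $x\in X$, let $u_x$ be the unique conformal isomorphism from $\C/\Z$ to the leaf through $x$ which sends $0$ to $x$ and the loop $\R/\Z$ to the class $h$. We claim that $(z,x)\mapsto u_x(z)$ is continuous when $x$ ranges over an open flow segment $\tau$. Let $x_n\to x$ in $\tau$. As there is no holonomy, projection along $\psi$ embeds an exhausting sequence of compact annuli in the leaf of $x$ into the leaves of $x_n$. If the exhaustion is slow enough, these embeddings $j_n$ converge to the inclusion and their dilatations tend to $1$. The maps $u_{x_n}^{-1}j_nu_x$ fix $0$ and induce the identity on $\pi_1$. By compactness of normalized quasiconformal embeddings, every subsequence subconverges to a conformal embedding $\C/\Z\to\C/\Z$ with these two properties. Such an embedding is the identity, which proves the claim.

By invariance of domain we obtain foliated charts $\C/\Z\times\tau\to X$. The real translations of $\C/\Z$ thus define a free continuous circle action on $X$. Its quotient is a connected surface $P$, foliated by lines with leaf space $L$, and $X\to P$ is a circle bundle. The group $G/H$ acts leafwise conformally on $X$. So it permutes the circles and acts properly discontinuously and cocompactly on $P$.

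This action is free. Suppose $g\in G/H$ fixes a point of $P$. Then $g$ has finite order and fixes a point of $L$. Since it preserves the orientation of $L$, it fixes all nearby points of $L$. On each corresponding annulus it is a conformal automorphism of finite order without fixed points, hence a real translation. So the fixed set of $g$ in $P$ is open as well as closed. It follows that $g$ acts trivially on $L$, and $g=1$.

Consequently $M$ is a circle bundle over the closed surface $P/(G/H)$, and $\F$ is pulled back from a foliation of that surface. The surface has Euler characteristic zero, as required.

If $\F$ were also taut, every leaf of the base would meet a closed transversal. After passing to the orientation cover if necessary, we would have a foliation of a torus without Reeb annuli. Such a foliation is a suspension \cite[Chapter I]{hh}, so $L\cong\R$. This contradicts branching.
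\end{proof}

\section{Branching of hyperbolic leaves}

In this section $\F$ is leafwise hyperbolic. Let $\nu_t$ converge to distinct leaves $\lambda$ and $\mu$. By (U2), $\core(\mu)$ lies in a closed gap $J$ of $\phi_\lambda$. We call $(\lambda,J)$ a \emph{turning gap}; the point $\phi_\lambda(J)$ is the turning point of \cite{kano}. The group $G$ acts on the set of turning gaps.

We treat the \emph{positive} case $\nu_t<\lambda$. The negative case follows by reversing the transverse orientation, which preserves (U1)--(U3). Write $J=[\xi^-,\xi^+]$ as an oriented arc, and note that $\xi^\pm\in\core(\lambda)$.

A \emph{frame} for $(\lambda,J)$ consists of a point $y$ in a leaf $\nu<\lambda$, a point $a\in\core(\lambda)$ and a closed arc $K\subset J$, such that:
\begin{enumerate}
\item[(F1)] $\phi_\kappa$ is nonconstant on $K$ for every $\kappa\in[\nu,\lambda)$;
\item[(F2)] $\angle_y(\xi^-,\xi^+)=\pi$, and $\angle_y(\sigma,\xi^\pm)\ge\frac12$ for all $\sigma\in K\cup\{a\}$.
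\end{enumerate}
By (F1), $\lambda$ is the first leaf of $[\nu,\lambda]$ at which $K$ collapses. The uniform bound in (F2) will allow us to compare different turning gaps.

\begin{lem}\label{exist}
For arbitrarily small $t$, there is a frame for $(\lambda,J)$ with $y\in\nu_t$.
\end{lem}

\begin{proof}
By (U2), $\phi_\mu(\xi^-)=\phi_\mu(\xi^+)$. Let $K$ be the preimage under $\phi_\mu$ of a nondegenerate closed arc missing this point. Then $K$ is an arc which meets $\core(\mu)$ and misses $\xi^\pm$, so $K\subset J$.

Apply (U3) at $\mu$ and at $\lambda$. There is $t_0>0$ such that, for $t\le t_0$, the arc $\phi_{\nu_t}(K)$ is nondegenerate and misses $\phi_{\nu_t}(\xi^\pm)$, and $\phi_{\nu_t}$ is nonconstant on $\Su\setminus J$. Neither arc bounded by $\xi^\pm$ is then collapsed, so the points $\phi_{\nu_t}(\xi^\pm)$ are distinct. We may take $t_0$ as small as we like.

Let $s_t\subset\nu_t$ be the geodesic from $\phi_{\nu_t}(\xi^-)$ to $\phi_{\nu_t}(\xi^+)$. Fix $k\in K$, and let $y_t$ be the orthogonal projection of $\phi_{\nu_t}(k)$ to $s_t$. For $\sigma\in\Su$, let $f_t(\sigma)\in[-\infty,\infty]$ be the signed distance along $s_t$ from $y_t$ to the projection of $\phi_{\nu_t}(\sigma)$. By (U3), this is continuous in $(t,\sigma)$. Also $f_t(\xi^\pm)=\pm\infty$.

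Points of $\core(\lambda)\setminus J$ accumulate at both ends of $J$: take preimages in the core of points approaching $\phi_\lambda(J)$ from either side. So we can choose $a^\pm\in\core(\lambda)\setminus J$ with
\[
f_{t_0}(a^-)<0<f_{t_0}(a^+).
\]
We claim that, as $t\to0$,
\begin{equation}\label{limits}
\sup_K|f_t|\to0
\qquad\text{and}\qquad
f_t(a^+)-f_t(a^-)\to0.
\end{equation}
In any disk model of $\nu_t$, suppressing $\phi_{\nu_t}$ on the right, we have
\[
f_t(\sigma)-f_t(\sigma')=
\log\frac{|\sigma-\xi^-|\,|\sigma'-\xi^+|}{|\sigma-\xi^+|\,|\sigma'-\xi^-|}.
\]
If the disks are centered on a transversal ending in $\mu$, the images of $\xi^\pm$ have a common limit, from which the image of $K$ stays away. If they are centered on a transversal ending in $\lambda$, the images of $\xi^\pm$ tend to $\phi_\lambda(J)$, from which the images of $a^\pm$ stay away. This proves \eqref{limits}.

The first limit does not involve $a^\pm$. So we may assume that $t_0$ was chosen, before $a^\pm$, with $\sup_K|f_t|\le1$ for all $t\le t_0$. By the second limit and the intermediate value theorem, there are $t\le t_0$ and $a\in\{a^-,a^+\}$ with $|f_t(a)|\le1$. Whenever $|f_t(\sigma)|\le1$, we have $\angle_{y_t}(\sigma,\xi^\pm)\ge2\arctan(1/e)>\frac12$. Hence $(y_t,a,K)$ is a frame.
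\end{proof}

\begin{lem}\label{rigid}
Let $(\lambda_n,J_n)$ be positive turning gaps with frames $(y_n,a_n,K_n)$. If the $y_n$ lie in a compact subset of $\wM$, then $(\lambda_n,J_n)$ has a constant subsequence.
\end{lem}

\begin{proof}
Write $J_n=[\xi_n^-,\xi_n^+]$, and let $\kappa_n$ be the leaf through $y_n$. Pass to a subsequence along which $y_n\to y$, $\xi_n^\pm\to\xi^\pm$, $a_n\to a$, and $K_n\to K$ in the Hausdorff topology. By (F2) and continuity of angles, $\xi^-,\xi^+,a$ are distinct and $K$ misses $\xi^\pm$. So $K$ lies in the interior of $[\xi^-,\xi^+]$. Discarding finitely many terms, we have
\begin{equation}\label{nested}
K_n\subset J_m\quad\text{for all }m,n.
\end{equation}
By (U3), we may also assume that some interval $\tau\subset L$ contains all $\kappa_n$ and satisfies $\phi_\kappa(\xi_n^-)\ne\phi_\kappa(\xi_n^+)$ for all $\kappa\in\tau$ and all $n$. Then no $\lambda_n$ lies in $\tau$. Finally, we may assume that every $\core(\lambda_n)$ meets three fixed disjoint open arcs around $\xi^-,\xi^+,a$.

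An arc containing $\core(\lambda_m)$ must contain one of these three arcs, so it cannot be a closed gap of $\phi_{\lambda_n}$. By (U2), $\lambda_m$ and $\lambda_n$ are comparable. Suppose $\lambda_m<\lambda_n$. Then
\[
\lambda_m\in[\kappa_m,\lambda_n]\subset\tau\cup[\kappa_n,\lambda_n],
\]
so $\lambda_m\in[\kappa_n,\lambda_n)$. By (F1), $\phi_{\lambda_m}$ is nonconstant on $K_n$, contradicting \eqref{nested}. Hence all $\lambda_n$ coincide. The $J_n$ are now fibers of one map, and they intersect by \eqref{nested}, so they coincide too.
\end{proof}

\begin{thm}\label{gaps}
Let $\F$ be leafwise hyperbolic. There are finitely many $G$-orbits of turning gaps. The stabilizer of each turning gap $(\lambda,J)$ is infinite cyclic, and one of its generators moves $\nu_t$ strictly toward $\lambda$ for all small $t$.
\end{thm}

\begin{proof}
By Lemma \ref{exist}, each orbit of positive turning gaps has a representative with a frame whose point $y$ lies in a fixed compact set. By Lemma \ref{rigid} there are finitely many orbits.

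Fix $(\lambda,J)$ and take frames with $y_n\in\nu_{t_n}$ and $t_n\to0$. The $y_n$ leave every compact set. Otherwise they accumulate at a point of a leaf $\kappa$ which equals $\lambda$ or is nonseparated from it. In both cases $\phi_\kappa(\xi^-)=\phi_\kappa(\xi^+)$, by (U2) in the second case, and this contradicts (F2). So, along a subsequence, there are distinct $g_n\in G$ such that the points $g_ny_n$ lie in a compact set. By Lemma \ref{rigid}, $g_m(\lambda,J)=g_n(\lambda,J)$ for some $m\ne n$. Thus the stabilizer is nontrivial. It is a discrete group of orientation preserving isometries of $\lambda$ fixing the ideal point $\phi_\lambda(J)$, so it is infinite cyclic.

A generator $g$ is a hyperbolic isometry of $\lambda$, because essential loops in $M$ cannot be arbitrarily short. Let $\eta$ be an endpoint of the fiber of $\phi_\lambda$ over its other fixed point. Then $g$ fixes $\xi^-,\xi^+,\eta$. For small $t$ these three points have distinct images in $S^1_\infty(\nu_t)$, by (U3) and the proof of Lemma \ref{exist}. If $g$ preserved $\nu_t$, it would therefore act on $\nu_t$ as the identity, which is impossible. Since $g$ fixes $\lambda$ and preserves its sides, $g$ or $g^{-1}$ is the required generator.
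\end{proof}

\section{Branching of Reebless foliations}

The obstruction to leafwise hyperbolicity lies in the invariant measures. We show that the leaves $\nu_t$ eventually avoid their supports. We then cut the supports out and close up what remains to a leafwise hyperbolic foliation. Throughout the section, $\nu_t$ converges to distinct leaves $\lambda$ and $\mu$, and we may assume $\nu_t<\lambda$.

We recall Dippolito's decomposition \cite{dip}, \cite[\S5.2]{cc}. Let $Z\subset M$ be a nonempty closed saturated set. The completion $\widehat U$ of a component $U$ of $M\setminus Z$ is a manifold bounded by finitely many leaves. For all but finitely many $U$ it is a \emph{product}, meaning an interval bundle whose fibers are compact segments of $\psi$. Each remaining $\widehat U$ is the union of a compact connected \emph{nucleus} and finitely many noncompact \emph{arms}. Each arm is a product, attached to the nucleus along an annulus of fibers which we call a \emph{suture}. We choose nuclei only for the nonproduct components.

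The closure $W$ of a lift of $U$ to $\wM$ is bounded by planes, so it is the universal cover of $\widehat U$. The lifted sutures, called \emph{walls}, cut $W$ into \emph{pieces}. Every wall separates $W$, so the pieces are arranged in a tree. Every leaf of the foliation induced on a wall meets every fiber, and a leaf in $\wM$ meets a fiber at most once. Hence a leaf meets each wall in a connected set, possibly empty. Replacing excursions through a wall by paths in that wall, we see that a leaf also meets each piece in a connected set.

The first lemma is in the spirit of Imanishi's work on foliations without holonomy \cite{ima}.

\begin{lem}\label{measure}
Let $m$ be an invariant transverse measure. For all small $t$, the leaf $\underline{\nu_t}$ lies outside the support of $m$.
\end{lem}

\begin{proof}
We treat the atomic and nonatomic parts of $m$ separately. In each case we assume the contrary and find an orbit of $\psi$ in $\wM$ meeting both $\lambda$ and $\mu$, which is absurd.

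Suppose $m$ is atomic. Atoms lie on compact leaves, and the union of the compact leaves is closed \cite{hae}. So $\underline{\nu_{t_n}}$ is compact for some $t_n\to0$, and $\underline\lambda$ is compact. For large $n$, each member of a finite generating set of $\stab(\lambda)$ fixes $\nu_{t_n}$. Otherwise, iterating it or its inverse would give infinitely many intersections of $\underline{\nu_{t_n}}$ with a compact transversal. Hence, for large $n$, the leaf $\nu_{t_n}$ is a graph over $\lambda$ along $\psi$. Every orbit through it meets $\lambda$, and some orbit through it meets $\mu$.

Now suppose $m$ has no atoms, and let $Z$ be its support. Let $N$ be the union of the nuclei for $Z$, possibly empty. Let $R_-$ and $R_+$ be the compact parts of $\partial N\cap Z$ through which the flow enters and leaves $N$. No leaf of $Z$ is isolated. So $R_-\cap R_+=\emptyset$, and every nontrivial forward flow segment starting on $R_+$ has positive measure. Also, the orbit of each point outside $\inte N$ meets $Z$, and so has positive measure. By compactness there are $\epsilon,d>0$ such that:
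\begin{enumerate}
\item[(a)] a flow segment of measure less than $\epsilon$ which misses $\inte N$ has duration less than $d$;
\item[(b)] no flow segment of measure less than $\epsilon$ runs forward from $R_+$ to $R_-$.
\end{enumerate}
We use the same letters $Z,N,R_\pm$ for the preimages in $\wM$.

Choose $\nu=\nu_t\subset Z$ with $t$ so small that $I=[\nu,\lambda]$ has measure less than $\epsilon$, and that there are $p,q\in\nu$ whose orbits meet $\lambda$ and $\mu$ respectively. Join $p$ to $q$ by a path $\gamma_0\subset\nu$. Let $S$ be the set of leaves of $[\nu,\lambda)$ meeting $R_-\cap\psi_{[0,d]}(\gamma_0)$. It is finite, because the components of $R_-$ form a locally finite family.

Call a point in a leaf of $I$ \emph{admissible} if it ends a forward flow segment, possibly trivial, which either starts on $\gamma_0$ and misses $\inte N$, or starts at a point of $R_+$ in a leaf of $I$. Such a segment has measure less than $\epsilon$. So (a) and (b) give:
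\begin{enumerate}
\item[(c)] every admissible point of $R_-$ lies in a leaf of $S\cup\{\lambda\}$.
\end{enumerate}

Let $\gamma$ be a path of admissible points joining the orbit of $p$ to that of $q$, in a leaf $\nu'\in[\nu,\lambda)$ contained in $Z$. The path $\gamma_0$ is an example. Let $\kappa$ be the first leaf of $S\cup\{\lambda\}$ with $\kappa\ge\nu'$. If the orbit of a point of $\gamma$ reaches $\kappa$, then by (c) it does not meet $R_-$ earlier. So it misses $\inte N$ on the way, and arrives in time less than $d$. The set of such points of $\gamma$ is therefore closed. It is also open, and contains the initial point. Thus all of $\gamma$ flows to an admissible path $\gamma'\subset\kappa$. If $\kappa=\lambda$, the orbit of $q$ meets $\lambda$ and we are done.

If $\kappa\in S$, then $I$ enters a nonproduct region $W$ at $\kappa$. Since leaves of $Z$ in $I$ accumulate at $\lambda$, it leaves $W$ at an upper boundary leaf $\kappa'<\lambda$. The endpoints of $\gamma'$ flow to $\kappa'$ without crossing a wall. Consider the shortest chain of pieces joining these two flow segments. Both $\gamma'$ and $\kappa'$ meet all pieces and walls of this chain. We build a path in $\kappa'$ along the chain as follows. In a nucleus piece we use any path in $\kappa'$; it lies in $R_+$. In an arm piece, whose top lies in $\kappa'$, we follow the tops of the fibers over $\gamma'$, replacing each excursion of $\gamma'$ through a wall by a path in the top edge of that wall. These edges also lie in $R_+$. We obtain an admissible path in $\kappa'$ joining the orbits of $p$ and $q$.

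Each repetition of this procedure passes a member of the finite set $S$. So it ends with $\kappa=\lambda$.
\end{proof}

We also need a standard description of the neighborhood of a torus leaf. We include a proof for $C^0$ foliations.

\begin{lem}\label{collar}
Suppose $U$ contains no compact leaf, and let $T\subset\partial\widehat U$ be a torus. Some loop in $T$ has contracting holonomy in $\widehat U$. Moreover, $T$ has arbitrarily thin collars bounded by a topologically transverse torus $T'$ on which the foliation is a suspension. A leaf in $\wM$ entering the interior of a lifted collar meets the corresponding lift of $T'$ in a nonempty connected set.
\end{lem}

\begin{proof}
Let $a,b$ be a basis of the stabilizer of a lift $\widetilde T$. They act on a one-sided neighborhood of $\widetilde T$ in $L$. They have no common fixed point there other than $\widetilde T$, since it would give a torus leaf in $U$. If both had fixed points accumulating at $\widetilde T$, we could take a fixed point $x$ of $b$ between two fixed points of $a$, and $a^nx$ would converge to a common fixed point. So we may assume that $b$ is a contraction.

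The $b$-translates of a short open interval ending at $\widetilde T$ form a line $\Lambda\subset L$, invariant under $a$ and $b$. Identify $\Lambda$ with $\R$ so that $b(s)=s+1$. Identify $\widetilde T$ with $\R^2$ so that $a$ and $b$ are the unit translations in $u$ and $v$. Recording the orbit and the leaf of a point identifies a thin open flow collar of $\widetilde T$ with a set $\{s>s_0(u,v)\}\subset\R^2\times\Lambda$, where $s_0$ is continuous and equivariant. For an integer $n$, put
\[
f(u,v)=n+(1-u)v+u\,a(v)\qquad(0\le u\le1),
\]
and extend by $f(u+1,v)=a(f(u,v))$. Then $f$ is continuous and equivariant, each map $v\mapsto f(u,v)$ is a homeomorphism onto $\Lambda$, and $f>s_0$ for large $n$. The graph of $f$ projects to the required torus.
\end{proof}

\begin{thm}\label{finite}
There are only finitely many $G$-orbits of branching leaves. For each branching side of a leaf $\lambda$, some loop in $\underline\lambda$ has contracting holonomy on that side.
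\end{thm}

\begin{proof}
If there is no nonzero invariant measure, Theorem \ref{gaps} applies. Otherwise a countable weighted sum gives an invariant measure whose support $Z$ contains the support of every other. In particular $Z$ contains all compact leaves. By Lemma \ref{measure}, for small $t$ the $\nu_t$ lie in a lift of one component $U$ of $M\setminus Z$. Its closure $W$ contains the incomparable leaves $\lambda$ and $\mu$, so $\widehat U$ is not a product. There are finitely many such $U$, and we fix one.

If $\underline\lambda$ is a torus, it is one of the finitely many boundary leaves of $\widehat U$, and Lemma \ref{collar} gives the holonomy. So assume it is not. If $\underline\mu$ is a torus, some $g\in\stab(\mu)\cong\Z^2$ moves $\lambda$. Then $g\lambda$ is another limit of $\nu_t$, and we replace $\mu$ by $g\lambda$. Thus we may assume that neither leaf covers a torus.

\smallskip
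\emph{Step 1: reduction to a compact piece.}
Remove from the nucleus of $\widehat U$ the collars of Lemma \ref{collar}, and call the resulting compact manifold $N$. Its transverse boundary consists of sutures and tori $T'$. Its closed boundary leaves have genus at least two. We now count the lifts of the tori $T'$ as walls too. Leaves still meet walls and pieces in connected sets.

Each of $\lambda,\mu$ has a point off the walls and outside the collars. Join the pieces containing these points by the shortest chain, with walls $A_1,\dots,A_n$. A collar piece has only one wall, so the $A_j$ are lifted sutures. For small $t$, the leaf $\nu_t$ meets both end pieces and hence every $A_j$. The leaves meeting $A_j$ form a compact interval in $L$, in which $\nu_t$ has a limit $\lambda_j$. Put $\lambda_0=\lambda$ and $\lambda_{n+1}=\mu$, and choose $j$ with $\lambda_j=\lambda\ne\lambda_{j+1}$. Replacing $\mu$ by $\lambda_{j+1}$, we obtain a piece $P$ in which $\nu_t\cap P$ converges to the distinct leaves $\lambda\cap P$ and $\mu\cap P$. Leaves meeting an arm piece are pairwise comparable, so $P$ covers $N$.

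No suture of $N$ is null-homotopic in $M$. Otherwise some wall of $P$ would be a compact annulus foliated by circles. By Reeb stability, the leafwise disks bounded by these circles would sweep out a product $D^2\times[0,1]$, forming one side of that wall in $W$. This compact side cannot contain an arm piece, so it would contain $P$. Then $\lambda$ and $\mu$ would be comparable. Hence all walls are simply connected, and by van Kampen's theorem $P$ is the universal cover of $N$.

\smallskip
\emph{Step 2: closing up with hyperbolic leaves.}
Double $N$ along its transverse boundary. Double the result along its boundary leaves, reversing the transverse orientation on the second half. Let $(M_0,\F_0)$ be the component containing $N$. No leaf of $N$ is a sphere. None is a disk either, since closed leaves in its transverse boundary are essential in $M$. So $\F_0$ has no sphere leaves.

The copies of the transverse boundary of $N$ form tori in $M_0$ foliated by suspensions. On each choose a closed transversal meeting all its leaves, and push it off $N$ along the leaves. Let $\Gamma$ be the resulting link. Replace a small foliated neighborhood $D^2\times S^1$ of each component of $\Gamma$ by $\Sigma\times S^1$, where $\Sigma$ is a one-holed torus and the new leaves are $\Sigma\times\{*\}$. This gives a closed oriented manifold $M'$ with a transversely oriented foliation $\F'$, which we make leafwise smooth by \cite{smooth}. Collapsing the handles and folding the doubles defines a retraction
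\[
r:M'\to N
\]
which sends leaves into leaves.

A nonzero invariant measure $m'$ of $\F'$ corresponds to one, $m_0$, of $\F_0$, and
\[
\chi(m')=\chi(m_0)-2m_0(\Gamma),\qquad\chi(m_0)\le0.
\]
If $m_0(\Gamma)>0$, then $\chi(m')<0$. If $m_0(\Gamma)=0$, the support of $m_0$ misses the transverse boundary of every copy of $N$. The restriction of $m_0$ to the interior of a copy is then an invariant measure of $\F$ concentrated on $U$, so it vanishes by the choice of $Z$. Thus $m_0$ is carried by closed boundary leaves of copies of $N$, and again $\chi(m')<0$. By Candel's theorem, $\F'$ is leafwise hyperbolic.

\smallskip
\emph{Step 3: conclusion.}
Because of the retraction, $P$ embeds in the universal cover of $M'$ as a leaf-preserving retract. So $\lambda\cap P$ and $\mu\cap P$ extend to distinct nonseparated leaves $\lambda'$ and $\mu'$ there. The foliation $\F'$ depends only on $N$, so Theorem \ref{gaps} leaves finitely many possibilities for $\underline{\lambda'}$. Each determines $\underline\lambda$, the leaf of $\F$ containing $r(\underline{\lambda'})$. This proves finiteness.

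The same theorem gives a loop $\gamma\subset\underline{\lambda'}$, which we may base in $N$, with contracting holonomy on the side of the $\nu_t$. The map $r$ fixes a transversal on that side, and sends leafwise paths near $\gamma$ to leafwise paths near $r\circ\gamma$. Hence the loop $r\circ\gamma\subset\underline\lambda$ has the same holonomy on that side.
\end{proof}

\section{Comparable sets}

For distinct nonseparated leaves $\kappa,\kappa'$, let $D(\kappa,\kappa')$ be the union of $\{\kappa\}$ and the component of $L\setminus\{\kappa\}$ not containing $\kappa'$. Call $(\kappa,\kappa')$ a \emph{jump from $\lambda$ to $\mu$} if $\lambda\in D(\kappa,\kappa')$ and $\mu\in D(\kappa',\kappa)$. These are the jumps of the unique minimal broken path from $\lambda$ to $\mu$; see \cite[\S2]{kano}. If $\lambda,\mu$ are incomparable, the jumps form a nonempty finite set, linearly ordered by inclusion of the sets $D(\kappa,\kappa')$. For the first jump, $\kappa$ is comparable with $\lambda$ but not with $\mu$.

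The next lemma is contained in \cite[Lemma 4.2]{kano}. We give a short proof.

\begin{lem}\label{jumps}
If $\lambda,\mu\in C_\alpha$ are incomparable, then $\alpha$ fixes every jump from $\lambda$ to $\mu$.
\end{lem}

\begin{proof}
The set $A=\bigcup_{n\in\Z}[\alpha^n\lambda,\alpha^{n+1}\lambda]$ is a fixed point or a line translated by $\alpha$. Define $A'$ likewise from $\mu$. Each is recovered from any of its points by the same formula, so they are disjoint.

Let $(\kappa,\kappa')$ be a jump, with $\nu_t\to\kappa,\kappa'$. Suppose $A\not\subset D(\kappa,\kappa')$. Then $A$ is a line containing $\kappa$ and $\nu_t$ for small $t$. We have $\alpha\kappa'\ne\kappa'$, since otherwise $\kappa$ and $\alpha\kappa$ would be two limits of $\nu_t$ in $A$. The line $A$ misses $\kappa'$ and $\alpha\kappa'$ and accumulates on both, so $D(\kappa',\kappa)$ is disjoint from its image under $\alpha$. As $A'$ contains $\mu$ and $\alpha\mu$, it leaves $D(\kappa',\kappa)$, and so contains $\nu_t$ for small $t$. This contradicts $A\cap A'=\emptyset$.

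Thus $A\subset D(\kappa,\kappa')$, and by symmetry $A'\subset D(\kappa',\kappa)$. It follows that $\alpha$ permutes the finitely many jumps. It preserves their order, so it fixes each.
\end{proof}

\begin{thm}\label{width}
If $M$ is hyperbolic, there is a number $w=w(\F)$ such that, for every nontrivial $\alpha\in G$, the set $C_\alpha$ contains at most $w$ pairwise incomparable leaves.
\end{thm}

\begin{proof}
The foliation has no torus leaves, so it is taut and leafwise hyperbolic. By Theorem \ref{gaps}, the orbits of turning gaps have representatives $x_1,\dots,x_k$ with infinite cyclic stabilizers. Each nontrivial element of $G$ lies in a unique maximal cyclic subgroup, which is its own normalizer. Let $E_i$ be the maximal cyclic subgroup containing $\stab(x_i)$, and put
\[
n=\sum_{i=1}^k[E_i:\stab(x_i)].
\]
If $\alpha\ne1$ fixes $gx_i$ and $hx_i$, then $gE_ig^{-1}=hE_ih^{-1}$, so $h\in gE_i$. Hence $\alpha$ fixes at most $n$ turning gaps. Let $S$ be the set of their leaves.

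Let $\lambda,\mu\in C_\alpha$ be incomparable, with first jump $(\kappa,\kappa')$. By Lemma \ref{jumps}, $\alpha$ fixes the turning gap determined by this pair. So $\kappa$ is a member of $S$ comparable with $\lambda$ and not with $\mu$. Pairwise incomparable leaves of $C_\alpha$ are therefore comparable with pairwise different subsets of $S$, and we may take $w=2^n$.
\end{proof}

\begin{rem}
A taut foliation with branching has infinitely many pairwise incomparable leaves, so Theorem \ref{width} does imply faithfulness. Indeed, let $\lambda,\mu$ be nonseparated, say with $\nu<\lambda,\mu$. Tautness gives $g\in G$ with $g\nu>\lambda$, and then the leaves $g^j\mu$ are pairwise incomparable.

Some hypothesis on $M$ is needed for the bound. In the toroidal Anosov foliations with infinite branching studied in \cite{fen}, one nontrivial element fixes infinitely many mutually nonseparated leaves.
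\end{rem}

\section{Branch loci and their stabilizers}

\begin{thm}\label{loci}
There are finitely many $G$-orbits of branch loci. For each branch locus $B$, the group $\stab(B)$ acts on $B$ with finitely many orbits and infinite point stabilizers. If $\F$ is leafwise hyperbolic, then $B$ is finite if and only if $\stab(B)\cong\Z$, and in that case every leaf of $B$ projects to a cylinder.
\end{thm}

\begin{proof}
A branch locus is determined by any one of its leaves together with the branching side. Hence an element of $G$ taking some leaf of $B$ into $B$ lies in $\stab(B)$. The first two assertions now follow from Theorem \ref{finite}, since $G$ is torsion-free.

If $\stab(B)\cong\Z$, the point stabilizers have finite index, so $B$ is finite. Also $\pi_1(\underline\lambda)\cong\Z$ for $\lambda\in B$, so $\underline\lambda$ is a cylinder. Conversely, let $\F$ be leafwise hyperbolic and $B$ finite. A subgroup of finite index in $\stab(B)$ fixes $B$ pointwise. It then fixes a turning gap, so it is cyclic by Theorem \ref{gaps}. An infinite torsion-free virtually cyclic group is isomorphic to $\Z$.
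\end{proof}

For leafwise hyperbolic foliations, Kano \cite[Theorem 5.7]{kano} proved that a generator of $\stab(B)$ is not a proper power if it acts nontrivially on the finite locus $B$. The following example shows that nontriviality of this action cannot be omitted. It uses the usual filling of ideal polygon bundles by saddles; see \cite[Example 3.7]{cd} and \cite{book,kano}.

\begin{ex}\label{divisible}
Take a linear Anosov map of the torus with positive eigenvalues and at least two fixed points. Let $\Sigma$ be a $4$-fold cyclic cover totally branched over two of these points, with deck generator $\rho$. Some power of the Anosov map lifts to a map $f_0$ fixing all separatrices at the two singularities. Then $f=\rho^2f_0$ is pseudo-Anosov, so its mapping torus $M$ is hyperbolic. The stable lamination of $f$ has an invariant transverse orientation. Its complement consists of two ideal octagons, each rotated by $f$ through four sides.

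In one octagon $O$, with vertices $v_0,\dots,v_7$, add the diagonals $v_0v_3$ and $v_4v_7$ as leaves. They are exchanged by $f$ and cut $O$ into three squares. The transverse orientation extends invariantly so that it alternates around each square. Suspend this lamination and fill all complementary regions by saddles. The resulting foliation is transversely oriented and has no compact leaves, so it is taut and leafwise hyperbolic.

A lift $O\times\R\subset\wM$ has stabilizer $\langle\beta\rangle$, where $\beta$ rotates $O$ through four sides. Let $Q$ be the square $v_0v_1v_2v_3$. At one end, the saddles filling $Q\times\R$ converge to exactly two opposite faces, which form a branch locus $B$. Any element of $\stab(B)$ preserves $Q\times\R$, hence $O\times\R$, and so is an even power of $\beta$. Conversely, $\beta^2$ fixes every face. Therefore $\stab(B)=\langle\beta^2\rangle$, and it acts trivially on $B$.
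\end{ex}

\end{document}
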